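# Pólya's inequality for Dirichlet eigenvalues of perturbed annuli and other domains with holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Pólya's inequality for the Dirichlet Laplacian from concentric annuli to multiply connected domains without symmetry. For a planar domain bounded by $m$ convex or concave arcs, we prove the inequality beyond an index depending only on $m$. We prove it for all eigenvalues if the domain is sufficiently thin or fills a sufficiently large proportion of an annulus, uniformly in the radii. For an arbitrary planar domain with $h$ holes, we prove it up to an error $O(h\log^2 n)$. As a by-product, we obtain it for every bounded planar open set up to the factor $\pi/(2\sqrt3)>0.9$, together with an analogue in all dimensions.

## §1. Introduction and main results

### §1.1. Preliminaries

For a bounded open set $\Omega\subset\mathbb R^2$ of area $|\Omega|$, write $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\dots$ for its Dirichlet eigenvalues. Pólya's conjecture [P1] states that
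$$|\Omega|\,\lambda_n(\Omega)>4\pi n\qquad\text{for all }n\in\mathbb N.\tag{1.1}$$
By Weyl's law, the constant $4\pi$ cannot be increased.

Pólya proved the non-strict inequality for tiling domains [P2]. Filonov, Levitin, Polterovich and Sher proved (1.1) for disks [FLPS1] and for all annuli $A_r=\{r<|x|<1\}$ [FLPS2]. Li [L] gave an analytic proof for annuli and extended the result to spherical shells. Tang and Wang [TW] recently proved (1.1) for all bounded simply connected domains; see also [Bau].

Much less is known when there are holes. The proofs for annuli rely on separation of variables. Further examples arise by removing sufficiently small holes from a fixed domain, see [JL], [L] and [TW, Remark 1.4]. For arbitrary open sets, the Li–Yau inequality [LY] gives (1.1) up to the factor $\frac12$. This was improved in [WX], and the best factor we know of is $\frac23$, due to Speciel [S].

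### §1.2. Main results

Let $\mathcal K_m$ be the class of bounded planar domains whose boundary consists of disjoint Jordan curves that can be divided into at most $m$ arcs in total, each lying on the boundary of a convex body. The domain may lie on either side of an arc. Examples are polygonal domains with $m$ sides, holes being allowed, and convex domains with $m-1$ convex holes.

**Theorem 1.1.** *For every $m$ there exist $\varepsilon_m,c_m>0$ and $n_m\in\mathbb N$ such that, for $\Omega\in\mathcal K_m$, the inequality*
$$|\Omega|\,\lambda_n(\Omega)\ge 4\pi n+c_m n^{1/8}\tag{1.2}$$
*holds*

*(i) for all $n$, if $\Omega$ is contained in an annulus or a disk $A$ with $|\Omega|\ge(1-\varepsilon_m)|A|$;*

*(ii) for all $n$, if the inradius $R$ of $\Omega$ satisfies $R^2\le\varepsilon_m|\Omega|$;*

*(iii) for all $n\ge n_m$, with no further assumption.*

The case $\Omega=A$ of (i) contains the main theorem of [FLPS2]. Note that $\varepsilon_m$ does not depend on the radii of $A$. Part (ii) applies, for instance, to all sufficiently thin rings between two convex curves. Together, (i) and (ii) prove Pólya's conjecture for the unit disk with a round hole of radius $r$ centred at distance $s$ from the origin, whenever $\min\{s,r,1-r\}$ is below an absolute constant.

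**Remark 1.2.** For a fixed smooth domain, (1.1) was known above a threshold depending on the domain, see [TW, Remark 1.4]. The point of (iii) is that a single threshold serves the whole non-compact class $\mathcal K_m$. We do not compute the constants, and we do not settle the indices $n<n_m$ outside cases (i) and (ii). In case (i), these finitely many indices are treated using (1.1) for disks and annuli [FLPS1, FLPS2].

The next two results require no boundary regularity. A *hole* of $\Omega$ is a bounded component of its complement.

**Theorem 1.3.** *There is an absolute constant $C$ such that every bounded planar domain with at most $h$ holes satisfies*
$$|\Omega|\,\lambda_n(\Omega)\ge4\pi n-Ch\log^2(n+1)\qquad\text{for all }n\in\mathbb N.$$

**Theorem 1.4.** *Every bounded open set $\Omega\subset\mathbb R^2$ satisfies*
$$|\Omega|\,\lambda_n(\Omega)\ge\frac{\pi}{2\sqrt3}\cdot4\pi n,\qquad \frac{\pi}{2\sqrt3}\approx0.9069 .$$
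*More generally, let $\Omega\subset\mathbb R^d$, $d\ge2$, be bounded and open, and let $\omega_d$ be the volume of the unit ball. Then*
$$n\le\kappa_d\,\frac{\omega_d|\Omega|}{(2\pi)^d}\,\lambda_n(\Omega)^{d/2},\qquad 
\kappa_d:=\frac{2\omega_{d-1}}{\omega_d\sqrt{d+1}}\Big(1+\frac1d\Big)^{d/2}<\sqrt{\frac{2e}{\pi}}<1.32 .$$

Pólya's conjecture corresponds to $\kappa_d=1$. The Li–Yau inequality gives $(1+2/d)^{d/2}$, which tends to $e$.

### §1.3. Ideas of the proof

Inner products are linear in the first argument. Set
$$q[u]:=\int\big(|\nabla u|^2-|u|^2\big).$$
If $\lambda_n(\Omega)<1-\mu$, the variational principle provides an $n$-dimensional space $E\subset C_c^\infty(\Omega)$ with
$$q[u]<-\mu\|u\|^2\qquad\text{for }u\in E\setminus\{0\}.\tag{1.3}$$
We bound $\dim E$ by sweeping $\Omega$ with a family of curves. The restriction of $u$ to the moving curve is recorded as a path in a Hilbert space.

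**Definition 1.5.** Let $G_0,G_1$ be non-negative Hermitian forms on a finite-dimensional complex space $E$. A *passage* from $G_0$ to $G_1$ consists of

- a bounded measurable family of Hilbert–Schmidt operators $B(\tau):\mathcal H'\to\mathcal H$, $\tau\in[\tau_0,\tau_1]$, between separable Hilbert spaces;
- functions $\xi\in L^2([\tau_0,\tau_1];\mathcal H')$ and $w\in H^1([\tau_0,\tau_1];\mathcal H)$, depending linearly on $u\in E$, such that
$$w'=B\xi,\qquad\|w(\tau_0)\|^2=G_0[u],\qquad\|w(\tau_1)\|^2=G_1[u].$$

Its *cost* is the number $\int\|B\|_{\mathrm{HS}}^2\,d\tau$. Its *energy* is the Hermitian form $\int\big(\|\xi\|^2-2\operatorname{Im}\langle w',w\rangle\big)\,d\tau$ on $E$.

**Theorem 1.6.** *If a passage from $0$ to $0$ has negative definite energy, then its cost is at least $\pi\dim E$.*

This is a variational counterpart of the eigenphase count in [TW]. It is also related to the matrix Prüfer transformation [Bar] and to the index of the dual action in Hamiltonian mechanics [E].

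Sweeping a region by vertical intervals gives a passage with energy at most $q$ and cost equal to a quarter of the area. This is exactly Pólya's constant. Three further steps are needed.

First, an interval splits when it meets a hole. We show that its two parts almost decouple after $O(\log^2n)$ linear conditions are imposed on $E$.

Second, this loss must be recovered. Along a nearly straight piece of the boundary, odd reflection lowers the cost in proportion to the length of the piece. A domain in $\mathcal K_m$ with $\lambda_n<1$ always has such a piece of length at least $cn^{1/8}$.

Third, for Theorem 1.3 the number of splittings must depend on the topology alone. For this we sweep by curves, using the transport equation built on the unilateral shift which Tang and Wang introduced in [TW].

### §1.4. Plan of the paper

In §2 we prove Theorem 1.6 and describe how passages are combined. In §3 we construct passages from straight sweeps and prove Theorem 1.4. The decoupling estimate is in §4, and the geometry of $\mathcal K_m$ is studied in §5. Theorem 1.1 is proved in §6 and Theorem 1.3 in §7.

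## §2. Passages and bounds on their costs

*Proof of Theorem 1.6.* The map $u\mapsto\xi$ is injective, since $\xi=0$ gives zero energy. We identify $E$ with its image. Partition $[\tau_0,\tau_1]$ into consecutive intervals $\Delta_j$ and put $B_j\xi:=\int_{\Delta_j}B\xi\,d\tau$. Then $\sum_j\|B_j\|_{\mathrm{HS}}^2$ equals the cost. Since $w(\tau_0)=0$,
$$\Big|\int\langle w',w\rangle\,d\tau-\sum_{l<j}\langle B_j\xi,B_l\xi\rangle\Big|\le\max_j|\Delta_j|\,\sup_\tau\|B\|^2\,\|\xi\|^2 .$$
On the finite-dimensional space $F:=\bigoplus_j\mathbf 1_{\Delta_j}E\supset E$, define an operator $T_0$ by
$$\langle T_0\xi,\xi\rangle=\|\xi\|^2+i\sum_j\|B_j\xi\|^2+2i\sum_{l<j}\langle B_j\xi,B_l\xi\rangle .$$
The imaginary part of this form is $\|\sum_jB_j\xi\|^2\ge0$, and it vanishes on $E$ because $w(\tau_1)=0$. For a sufficiently fine partition, the real part is negative definite on $E$. Moreover, $T_0$ is block triangular with diagonal blocks $I+iD_j$, where $D_j\ge0$ is a compression of $B_j^*B_j$.

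For a matrix $T$ with $\operatorname{Im}T>0$, let $\Theta(T)$ be the sum of the arguments, taken in $(0,\pi)$, of its eigenvalues. If $T$ acts on $F$, let $T_E$ be its compression to $E$ and let $T'$ be the Schur complement of $T_E$. Since $(T')^{-1}$ is a compression of $T^{-1}$, we have $\operatorname{Im}T'>0$. The identity $\det T=\det T_E\det T'$ gives
$$\Theta(T)-\Theta(T_E)-\Theta(T')\in2\pi\mathbb Z .$$
The left-hand side is continuous on the convex set $\{\operatorname{Im}T>0\}$ and vanishes at $iI$, so it vanishes identically. Thus $\Theta(T_E)\le\Theta(T)$.

Take $T=T_0+i\delta I$ and let $\delta\to0^+$. We obtain
$$\pi\dim E\le\sum_j\operatorname{tr}\arctan D_j\le\sum_j\|B_j\|^2_{\mathrm{HS}}.\qquad\square$$

Two operations on passages will be used repeatedly.

- A passage from $G_0$ to $G_1$ can be followed by one from $G_1$ to $G_2$, and the costs and energies add. Indeed, the final vectors of the first passage and the initial vectors of the second are related by an isometry between finite-dimensional spaces. We embed both passages in one Hilbert space so that these vectors coincide.
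- For any form $G\ge0$, a passage from $G_0$ to $G_1$ gives one from $G_0+G$ to $G_1+G$ with the same cost and energy. It suffices to add a constant orthogonal component to $w$.

Small mismatches between forms are repaired as follows.

**Lemma 2.1.** *Let $E$ be a Hilbert space of dimension at most $n$, and let $\delta>0$. Suppose that the forms $G_0,G_1\ge0$ satisfy $G_0[u]\le\|u\|^2$ and $|G_1[u]-G_0[u]|\le\delta^2\|u\|^2$. Then there is a passage from $G_0$ to $G_1$ with cost at most $n\delta$ and energy at most $3\delta\|u\|^2$.*

*Proof.* Write $G_j[u]=\|V_ju\|^2$ with operators $V_j\ge0$ on $E$. Operator monotonicity of the square root gives $\|V_1-V_0\|\le\delta$. On $[0,1]$ take
$$w=V_0u+\tau(V_1-V_0)u,\qquad B=\delta^{1/2}I,\qquad\xi=\delta^{-1/2}(V_1-V_0)u.$$
Then $\|\xi\|^2\le\delta\|u\|^2$ and $|\operatorname{Im}\langle w',w\rangle|=|\operatorname{Im}\langle w',V_0u\rangle|\le\delta\|u\|^2$. $\square$

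## §3. Straight sweeps

### §3.1. Arbitrary open sets

Write points of $\mathbb R^d$ as $(t,y)\in\mathbb R\times\mathbb R^{d-1}$. Let $M$ be a Fourier multiplier in $y$ with a bounded integrable symbol $\varphi(\eta)\ge0$.

**Lemma 3.1.** *Let $P$ be a bounded open subset of the slab $\{t_0<t<t_1\}$. Suppose that the functions $u\in E$ are smooth in the closed slab, and that $u$ and $u_t$ vanish in the open slab outside $P$. Then there is a passage from $\langle Mu(t_0,\cdot),u(t_0,\cdot)\rangle$ to $\langle Mu(t_1,\cdot),u(t_1,\cdot)\rangle$ with*
$$\text{cost}=\frac{|P|}{(2\pi)^{d-1}}\int\varphi\,d\eta,\qquad\text{energy}=\int_P\big(|u_t|^2-|Mu|^2\big).$$

*Proof.* Let $P_t$ be the section of $P$ at $t$. Put $K(t)=M^{1/2}\mathbf 1_{P_t}$ and $v(t)=M^{1/2}u(t,\cdot)$. Then
$$v'=Ku_t,\qquad K^*v=\mathbf 1_{P_t}Mu,\qquad\|K\|^2_{\mathrm{HS}}=(2\pi)^{1-d}|P_t|\int\varphi\,d\eta.$$
Let $U$ be the unitary solution of $U'=iUKK^*$, $U(t_0)=I$. Set $w=Uv$, $B=UK$ and $\xi=u_t+iK^*v$. Then $w'=B\xi$, and
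$$\|\xi\|^2-2\operatorname{Im}\langle w',w\rangle=\|\xi\|^2-2\operatorname{Re}\langle\xi,iK^*v\rangle=\|u_t\|^2-\|K^*v\|^2.\qquad\square$$

*Proof of Theorem 1.4.* By scaling, it suffices to show that $\lambda_n(\Omega)<1$ implies $n\le\kappa_d\,\omega_d(2\pi)^{-d}|\Omega|$. Take $E$ as in (1.3) with $\mu=0$. Apply Lemma 3.1 with $P=\Omega$ and
$$\varphi(\eta)=\frac{(1+a^2-|\eta|^2)_+}{2a},\qquad a=d^{-1/2}.$$
This gives a passage from $0$ to $0$. We have $|Mu|^2\ge2a\operatorname{Re}(\bar u\,Mu)-a^2|u|^2$, and the right-hand side vanishes outside $\Omega$. Hence, by Plancherel's theorem,
$$\int_\Omega|Mu|^2\ge\big\langle(2aM-a^2)u,u\big\rangle_{L^2(\mathbb R^d)}\ge\|u\|^2-\|\nabla_yu\|^2 .$$
The energy is therefore at most $q[u]$, and Theorem 1.6 gives
$$\pi n\le\frac{|\Omega|}{(2\pi)^{d-1}}\cdot\frac{\omega_{d-1}(1+a^2)^{(d+1)/2}}{(d+1)a}=\pi\kappa_d\,\frac{\omega_d|\Omega|}{(2\pi)^d}.$$
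In particular, $\kappa_2=2\sqrt3/\pi$. Log-convexity of the gamma function gives $\omega_{d-1}/\omega_d\le\sqrt{(d+1)/(2\pi)}$, whence $\kappa_d<\sqrt{2e/\pi}$. $\square$

### §3.2. Sharper bounds: sweeping by intervals

From now on $d=2$. Let $Y$ be the multiplier with symbol $(1-\eta^2)_+^{1/2}$. It is the convolution with the real even function
$$k(y)=\frac1{2\pi}\int_{-1}^1\sqrt{1-\eta^2}\,e^{i\eta y}\,d\eta,\qquad k(0)=\frac14 .$$

**Lemma 3.2.** *If $I$ is an open interval and $f\in C_c^\infty(I)$, then $\int_I|Yf|^2\ge\|f\|^2-\|f'\|^2$.*

*Proof.* Take the branch of $\sqrt{\eta^2-1}$ in the upper half-plane for which $\sqrt{\eta^2-1}-\eta$ belongs to the Hardy space $H^2$. Its boundary values define a multiplier $Z=X+iY$, where $X$ has a real symbol. By the Paley–Wiener theorem, $Zf$ vanishes on one side of $I$ and $Z^*f$ vanishes on the other. Therefore
$$\|f'\|^2-\|f\|^2=\langle Zf,Z^*f\rangle=\operatorname{Re}\int_IZf\,\overline{Z^*f}=\int_I\big(|Xf|^2-|Yf|^2\big).\qquad\square$$

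Suppose that a component of $\Omega\cap\{t_0<t<t_1\}$ has the form
$$P=\{t_0<t<t_1,\ a(t)<y<b(t)\}\tag{3.1}$$
with $a,b$ continuous. For $u\in E\subset C_c^\infty(\Omega)$, the function $\mathbf 1_Pu$ extends smoothly to the closed slab. Its trace $f_j$ on the line $t=t_j$ is the restriction of $u(t_j,\cdot)$ to a union of components of the section $\Omega_{t_j}$. Put $q_P[u]=\int_P(|\nabla u|^2-|u|^2)$, $\check f(y)=f(-y)$, and
$$g(x):=\int_0^xk(2y)\,dy=\frac1{2\pi}\int_0^1\frac{\sqrt{1-\eta^2}}{\eta}\,\sin(2x\eta)\,d\eta .$$
The function $g$ is continuous and tends to $\frac14$ at infinity. It is positive for $x>0$, because $\sqrt{1-\eta^2}/\eta$ is decreasing.

**Corollary 3.3.** *(a) There is a passage from $\langle Yf_0,f_0\rangle$ to $\langle Yf_1,f_1\rangle$ with energy at most $q_P$ and cost $|P|/4$.*

*(b) If $b\le0$, there is a passage from $\langle Yf_0,f_0\rangle-\operatorname{Re}\langle Yf_0,\check f_0\rangle$ to $\langle Yf_1,f_1\rangle-\operatorname{Re}\langle Yf_1,\check f_1\rangle$ with energy at most $q_P$ and cost*
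$$\int_{t_0}^{t_1}\Big(\frac{|a(t)|}4-g(|a(t)|)\Big)dt .$$

*Proof.* Part (a) follows from Lemma 3.1 with $M=Y$ and Lemma 3.2.

For (b), extend $\mathbf 1_Pu$ to a function odd in $y$ and divide it by $\sqrt2$. Apply the same two lemmas in the region $\{|y|<|a(t)|\}$. All functions involved are odd, so in the proof of Lemma 3.1 we may replace $K$ by $K\Pi$, where $\Pi$ is the projection onto odd functions. The energy is unchanged, while
$$\|K\Pi\|^2_{\mathrm{HS}}=\frac12\int_{-|a|}^{|a|}\big(k(0)-k(2y)\big)\,dy=\frac{|a|}4-g(|a|).\qquad\square$$

## §4. Splitting an interval

The next proof uses zeros clustering geometrically at a singularity, a device borrowed from Newman's rational approximation of $|x|$ [N].

**Lemma 4.1.** *Let $y_0\in\mathbb R$ and $p\in\mathbb N$. Consider compactly supported functions $f_-\in L^2(-\infty,y_0)$ and $f_+\in L^2(y_0,\infty)$. There are $2p^2$ linear conditions on $f_+$ which imply, for every $f_-$,*
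$$|\langle Yf_-,f_+\rangle|\le C\,2^{-p/2}\|f_-\|\,\|f_+\|,$$
*where $C$ is an absolute constant.*

*Proof.* Assume $y_0=0$. The entire functions
$$F_-(z)=\int f_-(y)e^{-izy}\,dy,\qquad F_+(z)=\int\overline{f_+(y)}\,e^{izy}\,dy$$
belong to $H^2$ of the upper half-plane, where $|F_\pm(z)|\le\|f_\pm\|(2\operatorname{Im}z)^{-1/2}$. By Cauchy's theorem,
$$\langle Yf_-,f_+\rangle=\frac1{2\pi}\int_\gamma\sqrt{1-z^2}\,F_-(z)F_+(z)\,dz,$$
where $\gamma$ is the polygonal path through $-1,\ -1+i,\ 1+i,\ 1$.

Require $F_+$ to vanish to order $p$ at the points $\pm1+i2^{-j}$, $0\le j<p$. Let $\beta$ be the Blaschke product with these zeros. Division by $\beta$ preserves the $H^2$ norm, so the bound on $F_+$ improves by the factor $|\beta(z)|\le1$.

At each $z\in\gamma$ with $\operatorname{Im}z\ge2^{-p}$, one of the zeros $z_*$ satisfies $|z-z_*|\le\frac12|z-\bar z_*|$. Hence $|\beta(z)|\le2^{-p}$ there. Since $|1-z^2|\le3\operatorname{Im}z$ on $\gamma$, the integral is bounded by a constant times
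$$\|f_-\|\|f_+\|\int_\gamma|\beta(z)|(\operatorname{Im}z)^{-1/2}\,|dz|\le C\,2^{-p/2}\|f_-\|\|f_+\|.\qquad\square$$

We shall apply this lemma to restrictions of $u$ to vertical lines. If $q[u]\le0$, these satisfy
$$\|u(t,\cdot)\|_{L^2(\mathbb R)}^2\le\|u\|\,\|u_t\|\le\|u\|^2.\tag{4.1}$$

## §5. Some properties of domains in $\mathcal K_m$

In this section and the next, the positive constants $c,C$ depend only on $m$, unless stated otherwise.

In any Cartesian coordinates, the boundary of $\Omega\in\mathcal K_m$ splits into at most $C$ arcs. Each is a vertical segment or the graph of a continuous monotone function that is convex or concave. We call the vertical lines through the ends of these arcs *cutting lines*. They divide $\Omega$ into at most $C$ *cells* of the form (3.1). Every vertical line meets $\Omega$ in at most $C$ intervals.

**Lemma 5.1.** *There is $\rho=\rho_m\in(0,1)$ with the following property. If $\Omega\in\mathcal K_m$ and $\lambda_n(\Omega)<1$, then at least $n$ open unit lattice squares contain the centre of a disk of radius $\rho$ lying in a cell.*

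*Proof.* Call a lattice square $Q$ *full* if $|Q\cap\Omega|>\frac12$. Let $u\in C_c^\infty(\Omega)$. On a square that is not full, $|\int_Qu|^2\le\frac12\int_Q|u|^2$, so the Poincaré inequality gives $\int_Q|\nabla u|^2\ge\frac{\pi^2}2\int_Q|u|^2$. The same bound holds on a full square if $\int_Qu=0$. Thus there are at least $n$ full squares.

A monotone curve or a vertical line meets a lattice square of side $3$ in a connected set of length at most $6$. Its $\rho$-neighbourhood therefore covers area at most $16\rho$ of any unit square. Choose $\rho$ so that the neighbourhoods of all boundary arcs and cutting lines together cover area at most $\frac12$. Every full square then contains a point of $\Omega$ outside these neighbourhoods. $\square$

**Lemma 5.2.** *Let $\sigma\in(0,1)$, $\Omega\in\mathcal K_m$ and $\lambda_n(\Omega)<1$, with $n$ sufficiently large in terms of $m$ and $\sigma$. After a rigid motion and the addition of two cutting lines, one of the cells (3.1) satisfies*
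$$t_1-t_0\ge c\sqrt\sigma\,n^{1/8},\qquad-\sigma\le b\le0,\qquad b-a\ge\rho/2 .$$

*Proof.* **Step 1: a long segment.** By Lemma 5.1, one cell $P$ contains $cn$ disks of radius $\rho$ with centres in distinct lattice squares. Write $P=P^*\setminus(H_1\cup H_2)$, where $P^*$ is open and convex and each $H_i$ is closed and convex, or empty. Here $H_1$ is the region above $b$ if $b$ is not concave, and $H_2$ is the region below $a$ if $a$ is not convex.

Let $L\ge1$. Divide the unit circle into at most $CL$ arcs of length at most $\rho/(2L)$. Sort the centres $x$ according to the arcs containing the unit vectors $\nabla\operatorname{dist}(x,H_i)$, for the non-empty $H_i$. There are at most $CL^2$ classes, and a class of diameter less than $L$ has at most $CL^2$ elements. Hence, for $L=cn^{1/4}$, some class contains points $x,x'$ with $|x-x'|\ge L$.

Along the segment from $x$ to $x'$, the distance to $H_i$ is convex and is at least $\rho$ at both ends. Its derivatives at the two ends differ by at most $\rho/(2L)$. If the derivative at $x'$ is non-positive, the distance is at least $\rho$ throughout. Otherwise the derivative at $x$ is at least $-\rho/(2L)$, and the distance is at least $\rho/2$ on the initial part of length $L$. Since $P^*$ is convex, the $\rho/2$-neighbourhood of this initial part lies in $\Omega$.

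**Step 2: a nearly straight boundary arc.** Move this segment to the $t$-axis and form the cells in the new coordinates. One of them contains a subsegment, which we may take to be $(0,3L')\times\{0\}$ with $L'=cL\ge1$. Over this subsegment, the upper boundary $b$ of the cell satisfies $b\ge\rho/2$, and the region $0<y<b(t)$ lies in $\Omega$.

The graph of $b$ over $[L',2L']$ has length at least $L'$, and its direction turns by at most $\pi/2$ in total. Put $\ell=(\sigma L'/\pi)^{1/2}$. The graph contains at least $L'/(2\ell)$ non-overlapping arcs of length $\ell$. On one of them, $\Gamma$, the direction varies by at most $\pi\ell/L'=\sigma/\ell$.

Let $x\in\Gamma$ be at arc distance at least $1$ from the ends of $\Gamma$. The open disk of radius $\rho/2$ about $x$ lies in $\{0<t<3L',\ y>0\}$. It meets the graph of $b$ only in points of $\Gamma$, because an arc of a monotone graph is at most $\sqrt2$ times as long as its chord.

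**Step 3: the cell.** Rotate again so that a tangent to $\Gamma$ is horizontal, with $\Omega$ below it. After a translation, $\Gamma$ is a graph lying in $\{-\sigma\le y\le0\}$. For each $x$ as in Step 2, the open vertical segment of length $\rho/2$ below $x$ does not meet $\Gamma$, and so lies in $\Omega$. For large $n$, these points $x$ project onto an interval of length at least $\ell/2$. Add cutting lines at its ends. One of the at most $C$ cells directly below this part of $\Gamma$ has the required properties. $\square$

## §6. Domains in $\mathcal K_m$: proof of Theorem 1.1

### §6.1. Large indices

Put $g_0:=\inf_{x\ge\rho/2}g(x)\in(0,\frac14]$ and $\sigma:=2g_0$. Let $n$ be large in terms of $m$. Rescale $\Omega$ so that $\lambda_n(\Omega)=1-2/n$, and take $E$ as in (1.3) with $\mu=1/n$.

Let $P_*$ be the cell given by Lemma 5.2. For $P_*$ we use the passage of Corollary 3.3(b). Since $\rho/2\le|a|\le b-a+\sigma$, its cost is at most
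$$\frac{|P_*|}4+\Big(\frac\sigma4-g_0\Big)(t_1-t_0)\le\frac{|P_*|}4-cn^{1/8}.$$
For all other cells we use Corollary 3.3(a). Combining the passages of the cells in one slab gives a passage between the sums of their end forms.

It remains to join neighbouring slabs. On a cutting line, let $f_1,f_2,\dots$ be the restrictions of $u$ to the components of the section of $\Omega$. The sum of the end forms on either side of the line differs from $\sum_i\langle Yf_i,f_i\rangle$ by at most $C$ terms. These have the form $\langle Yf_i,f_j\rangle$ with $i\ne j$, or $-\operatorname{Re}\langle Yf,\check f\rangle$ with $f$ a trace of $\mathbf 1_{P_*}u$.

Lemma 4.1 applies to each such term. Put $\delta=n^{-2}$ and take $p=\lceil C\log n\rceil$. By (4.1), there is a subspace $E'\subset E$ with
$$\dim E'\ge n-C\log^2n$$
on which the two sums at every cutting line differ by at most $\delta^2\|u\|^2$. Each sum is at most $\|u\|^2$, again by (4.1). We can therefore join them by Lemma 2.1.

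The functions $u$ vanish on the first and last cutting lines. We have thus constructed a passage from $0$ to $0$ on $E'$ with
$$\text{cost}\le\frac{|\Omega|}4-cn^{1/8}+Cn\delta,\qquad\text{energy}\le q[u]+C\delta\|u\|^2 .$$
For large $n$ the energy is negative definite, by (1.3). Theorem 1.6 gives
$$|\Omega|\ge4\pi n+cn^{1/8}-C\log^2n .$$
Multiplying by $\lambda_n(\Omega)=1-2/n$ proves (1.2) for $n\ge n_m$. This is part (iii).

### §6.2. Small indices

We may assume $n_m\ge2$. For (i), set
$$\theta:=\min_{n<n_m}\ \inf_A\frac{|A|\lambda_n(A)}{4\pi n},$$
where $A$ ranges over all annuli and disks. We claim that $\theta>1$.

Fix $n$. The function $r\mapsto|A_r|\lambda_n(A_r)$ is continuous on $(0,1)$ and exceeds $4\pi n$ by [FLPS2, Theorem 1.1]. By domain monotonicity, its lower limit as $r\to0$ is at least the value for the disk, which exceeds $4\pi n$ by [FLPS1]. As $r\to1$ it tends to infinity, because the radial part of the Rayleigh quotient gives $\lambda_1(A_r)\ge r\pi^2/(1-r)^2$. This proves the claim.

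Choose $\varepsilon_m$ so that $(1-\varepsilon_m)\theta\ge(1+\theta)/2$. Under the assumptions of (i), for $n<n_m$,
$$|\Omega|\lambda_n(\Omega)\ge(1-\varepsilon_m)|A|\lambda_n(A)\ge4\pi n+2\pi(\theta-1)n .$$
After decreasing $c_m$, this proves (i).

For (ii), Lemma 5.1 with $n=1$ and scaling give $\lambda_1(\Omega)\ge\rho^2/R^2$. Hence $|\Omega|\lambda_n(\Omega)\ge\rho^2/\varepsilon_m$ for all $n$. After decreasing $\varepsilon_m$, this implies (1.2) for $n<n_m$. $\square$

## §7. Arbitrary boundaries: proof of Theorem 1.3

### §7.1. Sweeping by curves

Write $z=t+iy$. For a function $f$ on a vertical line, put
$$\mathfrak a[f]:=2\operatorname{Im}\iint_{y'<y}k(y-y')f(y')\overline{f(y)}\,dy'\,dy .$$

The transport equation in the next proof, and the use of its rank-one commutator to produce the area, come from [TW, §§2–3]. We apply the equation to arbitrary test functions and compute the resulting energy.

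**Lemma 7.1.** *Let $z(\tau,s)$ be a smooth orientation-preserving embedding of a rectangle $[\tau_0,\tau_1]\times[s_0,s_1]$, with image $P$. Suppose that all $u\in E\subset C_c^\infty(\mathbb R^2)$ vanish on the sides $s=s_0,s_1$. Suppose also that each side $\tau=\tau_j$ is either a vertical segment traversed upwards, with $f_j$ the restriction of $u$ to it, or a curve on which all $u\in E$ vanish, with $f_j:=0$. Then there is a passage from $\langle Yf_0,f_0\rangle$ to $\langle Yf_1,f_1\rangle$ with cost $|P|/4$ and energy*
$$\int_P\big(4|u_{\bar z}|^2-|u|^2\big)+\mathfrak a[f_0]-\mathfrak a[f_1].$$

*Proof.* Let $S$ be the unilateral shift on $\ell^2(\mathbb N_0)$ and let $e_0$ be the first basis vector. Then $S^*e_0=0$ and $[S^*,S]=\langle\cdot,e_0\rangle e_0$. Let $J=\operatorname{Im}(\bar z_\tau z_s)>0$ be the Jacobian. For $\alpha\in\{\tau,s\}$ put
$$A_\alpha=\tfrac12(z_\alpha S-\bar z_\alpha S^*),\qquad F_\alpha=\tfrac12u\,z_\alpha e_0 .$$
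The operators $A_\alpha$ are skew-adjoint, and direct computation gives
$$\begin{gathered}\partial_\tau A_s=\partial_sA_\tau,\qquad[A_s,A_\tau]=\tfrac i2J\langle\cdot,e_0\rangle e_0,\\ A_sF_\tau=A_\tau F_s,\qquad\partial_\tau F_s-\partial_sF_\tau=iJu_{\bar z}\,e_0 .\end{gathered}\tag{7.1}$$

Solve $\partial_s\psi=A_s\psi+F_s$ with $\psi(\tau,s_0)=0$, and set
$$\chi=\partial_\tau\psi-A_\tau\psi-F_\tau,\qquad\psi_0=\langle\psi,e_0\rangle,\qquad\zeta=\psi_0+2u_{\bar z}.$$
By (7.1),
$$\partial_s\chi=A_s\chi+\tfrac i2J\zeta e_0,\qquad\chi(\tau,s_0)=0 .$$
Let $W(\tau,s)$ be the unitary propagator of $A_s$ from $s$ to $s_1$. Then $\chi(\tau,s_1)=K(\tau)\xi(\tau)$, where
$$\xi=\sqrt J\,\zeta\in L^2(s_0,s_1),\qquad K\xi=\frac i2\int_{s_0}^{s_1}\sqrt J\,\xi\,We_0\,ds,\qquad\|K\|_{\mathrm{HS}}^2=\frac14\int_{s_0}^{s_1}J\,ds .$$
Let $U(\tau)$ be a unitary solution of $U'=-UA_\tau(\tau,s_1)$. With $w=U\psi(\tau,s_1)$ and $B=UK$ we have $w'=B\xi$. This is a passage of cost $|P|/4$, and $\langle w',w\rangle=\langle\chi,\psi\rangle|_{s=s_1}$.

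To find its energy, put $\beta_\alpha=\operatorname{Im}\langle\psi,F_\alpha\rangle$. Using (7.1) again,
$$\begin{aligned}\partial_s\operatorname{Im}\langle\chi,\psi\rangle&=\operatorname{Im}\langle\chi,F_s\rangle+\tfrac12J\operatorname{Re}(\zeta\bar\psi_0),\\
\partial_\tau\beta_s-\partial_s\beta_\tau&=\operatorname{Im}\langle\chi,F_s\rangle-\tfrac12J|u|^2-J\operatorname{Re}(u_{\bar z}\bar\psi_0).\end{aligned}$$
Subtract these identities and integrate in $s$. Since $\beta_\tau=0$ at $s=s_0,s_1$, we obtain
$$\|\xi\|^2-2\operatorname{Im}\langle w',w\rangle=\int\big(4|u_{\bar z}|^2-|u|^2\big)J\,ds-2\frac{d}{d\tau}\int\beta_s\,ds .\tag{7.2}$$

Finally, let $H=\frac12(S+S^*)$. On an upward vertical side,
$$\psi(y)=\frac i2\int_{y'<y}f_j(y')\,e^{i(y-y')H}e_0\,dy'.$$
The spectral measure of $H$ at $e_0$ is the semicircle law $\frac2\pi\sqrt{1-\eta^2}\,d\eta$, so $\langle e^{iyH}e_0,e_0\rangle=4k(y)$. It follows that $\|w(\tau_j)\|^2=\langle Yf_j,f_j\rangle$ and that $2\int\beta_s\,ds=\mathfrak a[f_j]$ at $\tau=\tau_j$. On a side where $u$ vanishes, $\psi=0$ and both formulas are trivial. Integrating (7.2) completes the proof. $\square$

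### §7.2. Cutting a polygonal domain

Let $\Omega$ be a domain bounded by disjoint simple polygons whose vertices have distinct abscissas. A *tip* is a reflex vertex at which $t$ has a local extremum along $\partial\Omega$. Its *chord* is the maximal vertical segment in $\overline\Omega$ through it. The tip divides its chord into a lower and an upper half. When we cut along the chord, the whole chord becomes a *cut side* on one side of the line, and its two halves become cut sides on the other.

**Lemma 7.2.** *If $\Omega$ has $h$ holes, it can be cut along the chords of at most $8h$ tips into simple polygons with at most two cut sides each. If a piece has two cut sides, their abscissas differ. The piece adjoins the one with the smaller abscissa from the right, and the other from the left.*

*Proof.* There is nothing to prove if $h=0$. Otherwise, collapse each component of each vertical section of $\overline\Omega$ to a point. The result is the Reeb graph of $t$, which is connected and has $h$ independent cycles. Its vertices have degree one or three, the latter corresponding to tips, and $t$ is strictly monotone on each edge.

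Delete leaves repeatedly until none remain. The remaining graph has $2h-2$ vertices of degree three, and we mark them. If $h\ge2$, they divide it into $3h-3$ arcs. If $h=1$, the remaining graph is a cycle. We then mark its leftmost vertex and obtain one arc.

Call an arc *good* if $t$, restricted to the arc, has a local minimum at one end and a larger local maximum at the other. Every arc can be divided into good ones by marking at most two interior extrema of $t$:

- If both ends are local minima, mark the global maximum. If both are local maxima, mark the global minimum.
- If the ends are of different types and the arc is not good, then $t$ is not monotone on it. Starting from the end which is a local minimum, mark the first local maximum. This cuts off a good arc, and the previous case applies to the rest.

At most $8h$ vertices are marked, and all are tips. Cut $\Omega$ along their chords. Each piece corresponds to a tree in the Reeb graph, and is therefore simply connected. This tree is either a good arc with deleted trees attached, or a deleted tree attached at a marked vertex. The piece has two cut sides in the first case, positioned as claimed, and one in the second. $\square$

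### §7.3. Assembling the passages

Let $h\ge1$. We may assume $n>32h$, since otherwise the theorem is trivial for large $C$. Rescale so that $\lambda_n(\Omega)=1-2/n$, and take $E$ as in (1.3) with $\mu=1/n$.

Choose a polygonal domain compactly contained in $\Omega$ and containing the supports of all $u\in E$. Fill in those of its holes that lie in $\Omega$. Each remaining hole contains a hole of $\Omega$, so at most $h$ remain. After a rotation, we can apply Lemma 7.2.

Map a rectangle conformally onto each piece. We send its left side to the cut side which the piece adjoins from the right, and its right side to the cut side which the piece adjoins from the left. A missing cut side is replaced by a segment of the uncut boundary. By the reflection principle, the map is smooth up to the open vertical sides, and it traverses the cut sides upwards. All $u\in E$ vanish near the horizontal sides. Thus Lemma 7.1 applies to a slightly shorter rectangle, and gives a passage of cost at most a quarter of the area of the piece.

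At a marked tip, let $f_-$ and $f_+$ be the restrictions of $u$ to the lower and upper halves of the chord. The end forms on the two sides of the chord sum to
$$\langle Y(f_-+f_+),f_-+f_+\rangle\qquad\text{and}\qquad\langle Yf_-,f_-\rangle+\langle Yf_+,f_+\rangle .$$
These differ by $2\operatorname{Re}\langle Yf_-,f_+\rangle$. The boundary terms in the energies contribute
$$\pm\big(\mathfrak a[f_-+f_+]-\mathfrak a[f_-]-\mathfrak a[f_+]\big)=\pm2\operatorname{Im}\langle Yf_-,f_+\rangle .$$
Put $\delta=n^{-2}$. By Lemma 4.1 and (4.1), there is a subspace $E'\subset E$ of codimension at most $Ch\log^2n$ on which $2|\langle Yf_-,f_+\rangle|\le\delta^2\|u\|^2$ at every marked tip. Here $C$ is absolute.

Take the marked tips in order of increasing abscissa. At each tip, first perform the passages of the pieces ending on its chord. By Lemma 7.2, each of them starts from $0$ or from a form produced at an earlier tip. Then cross the chord by Lemma 2.1, keeping all other forms fixed. After the last tip, perform the remaining passages, which end at $0$.

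Since $\int4|u_{\bar z}|^2=\int|\nabla u|^2$, the resulting passage from $0$ to $0$ has
$$\text{cost}\le\frac{|\Omega|}4+8hn\delta\le\frac{|\Omega|+1}4,\qquad\text{energy}\le q[u]+32h\delta\|u\|^2 .$$
The energy is negative definite on $E'$, because $32h\delta<1/n$. Theorem 1.6 gives $|\Omega|+1\ge4\pi(n-Ch\log^2n)$. Multiplying by $\lambda_n(\Omega)=1-2/n$ and enlarging $C$ proves the theorem for $h\ge1$.

If $h=0$, there are no cuts and we may take $\mu=0$. The same argument shows that $\lambda_n(\Omega)<1$ implies $|\Omega|\ge4\pi n$. By scaling, this is the non-strict form of the theorem of Tang and Wang. $\square$

## References

[Bar] J. H. Barrett, *A Prüfer transformation for matrix differential equations*, Proc. Amer. Math. Soc. **8** (1957), 510–518.

[Bau] M. Baur, *Exact Weyl formula for rectifiable Jordan domains*, arXiv:2612.01944.

[E] I. Ekeland, *Convexity Methods in Hamiltonian Mechanics*, Springer, 1990.

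[FLPS1] N. Filonov, M. Levitin, I. Polterovich, D. A. Sher, *Pólya's conjecture for Euclidean balls*, Invent. Math. **234** (2023), 129–169.

[FLPS2] N. Filonov, M. Levitin, I. Polterovich, D. A. Sher, *Pólya's conjecture for Dirichlet eigenvalues of annuli*, J. London Math. Soc. **113** (2026), e70425.

[JL] R. Jiang, F. Lin, *Pólya's conjecture up to ε-loss and quantitative estimates for the remainder of Weyl's law*, Comm. Pure Appl. Math. (2026), e70058.

[L] Y. Li, *Pólya's conjecture for Dirichlet eigenvalues of spherical shells and Aharonov–Bohm annuli*, arXiv:2610.27707.

[LY] P. Li, S.-T. Yau, *On the Schrödinger equation and the eigenvalue problem*, Comm. Math. Phys. **88** (1983), 309–318.

[N] D. J. Newman, *Rational approximation to $|x|$*, Michigan Math. J. **11** (1964), 11–14.

[P1] G. Pólya, *Mathematics and Plausible Reasoning*, Princeton University Press, 1954.

[P2] G. Pólya, *On the eigenvalues of vibrating membranes*, Proc. London Math. Soc. (3) **11** (1961), 419–433.

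[S] R. Speciel, *Planar Dirichlet eigenvalue bounds from a trace identity*, arXiv:2610.05636.

[TW] Q. Tang, Z. Wang, *Strict Dirichlet Pólya inequality for simply connected planar domains*, arXiv:2610.13139.

[WX] Y. Wang, H. Xie, *Improved leading coefficient in the individual Berezin–Li–Yau bound via energy orthogonality*, arXiv:2609.23923; see also arXiv:2611.01741.
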